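\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbf R}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Flows of $BV$ vector fields]{Pointwise regularity and characterization\\ of flows of $BV$ vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the regular Lagrangian flow $X$ of a vector field in $L^1(0,T;BV_{loc}(\R^n))$ satisfies a Haj\l asz type inequality
$$
|X(t,x)-X(t,y)|\le |x-y|(g(x)+g(y)),\quad x,y\in\R^n\setminus E,
$$
with $g$ finite and $E$ of measure zero. Thus the flow is Lipschitz outside sets of arbitrarily small measure, and it is approximately differentiable almost everywhere. This is new already for divergence free fields in $W^{1,1}$. We also show that the flow is stable at a linear rate under $L^1$-perturbations of the field, and we characterize its trajectories by a condition on the individual curve.
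\end{abstract}

\maketitle

\section{Introduction}

Much of the first order calculus of Sobolev functions can be based on the inequality
\begin{equation}\label{eq:haj}
|u(x)-u(y)|\le |x-y|(g(x)+g(y)),\quad x,y\in\R^n\setminus E,\quad |E|=0 .
\end{equation}
For $p>1$ one may take $g\in L^p$ exactly when $Du\in L^p$, as Haj\l asz showed in \cite{Ha}. The case $p=1$ was settled by Koskela and Saksman \cite{KS}: an integrable $g$ exists exactly when $Du$ lies in the Hardy space $H^1$. Arguments that integrate $g$ therefore stop at the Hardy-Sobolev space and do not reach $W^{1,1}$ or $BV$. The present paper deals with a central instance of this obstruction, the regularity of flows of vector fields.

Let $b:(0,T)\times\R^n\to\R^n$ be a Borel vector field. A Borel map $X:[0,T]\times\R^n\to\R^n$ is a {\it regular Lagrangian flow} of $b$ if, for almost every $x$, the curve $X(\cdot,x)$ is an absolutely continuous solution of
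$$
\gamma'(t)=b(t,\gamma(t)),\qquad \gamma(0)=x,
$$
and if there is a constant $\Theta$ with
\begin{equation}\label{eq:comp}
|\{x: X(t,x)\in E\}|\le \Theta|E|\quad\mbox{for all $t$ and all Borel sets $E$.}
\end{equation}
For bounded fields with bounded divergence, existence and uniqueness are due to DiPerna and Lions \cite{DL} in the class $L^1(0,T;W^{1,1}_{loc})$ and to Ambrosio \cite{Am} in $L^1(0,T;BV_{loc})$. Bianchini and Bonicatto \cite{BB} treated nearly incompressible $BV$ fields, and thereby proved the compactness conjecture of Bressan \cite{Br2}.

In the Cauchy-Lipschitz theory the solution also depends on the initial point in a Lipschitz manner. For fields in $W^{1,p}$ with $p>1$, Ambrosio, Lecumberry and Maniglia \cite{ALM} showed that this persists outside a set of small measure. Crippa and De Lellis \cite{CD} gave a quantitative proof, which also covers $Db\in L\log L$. Its mechanism is that \eqref{eq:haj} for $b(t,\cdot)$ gives
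\begin{equation}\label{eq:log}
\Big|\frac{d}{dt}\log|X(t,x)-X(t,y)|\Big|\le g(t,X(t,x))+g(t,X(t,y)),
\end{equation}
and that by \eqref{eq:comp} an integrable $g$ is integrable along almost every trajectory. In view of \cite{KS}, the natural range of this argument is the class of Hardy-Sobolev fields.

Whether the conclusion holds for $W^{1,1}$ and $BV$ fields has, to our knowledge, remained open. Le Bris and Lions \cite{LL} proved differentiability in measure for $W^{1,1}$, and Bianchini and De Nitti \cite{BD} did so for $BV$. By Ambrosio and Mal\'y \cite{AM} this property is strictly weaker than approximate differentiability. Jabin \cite{Ja} and Nguyen \cite{Ng} found Lagrangian estimates that give uniqueness and compactness, but no Lipschitz bounds. Bonicatto and Marconi \cite{BM} obtained such bounds for autonomous divergence free $BV$ fields in the plane. On the negative side, Bressan's mixing conjecture \cite{Br1}, which would follow from the estimate of \cite{CD} at $p=1$ and which holds for Hardy-Sobolev fields \cite{HSSS}, was recently disproved by Bou-Rabee and Cooperman \cite{BC}.

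Our main result answers the question affirmatively, in every dimension and with no hypothesis on the divergence.

\begin{theorem}\label{th:main}
Let $b\in L^1(0,T;BV_{loc}(\R^n))$ and let $X$ be a regular Lagrangian flow of $b$. Then there are a measurable function $g:\R^n\to[1,\infty)$ and a set $E$ of measure zero such that
\begin{equation}\label{eq:main}
\frac{|x-y|}{g(x)+g(y)}\le |X(t,x)-X(t,y)|\le |x-y|(g(x)+g(y))
\end{equation}
for all $t\in[0,T]$ and $x,y\in\R^n\setminus E$. In particular, each $X(t,\cdot)$ is approximately differentiable almost everywhere, with an invertible differential.
\end{theorem}

In \eqref{eq:log} one integrates the maximal function of $Db$ along a trajectory. We reverse the order: the means of $|Db|$ over balls of a fixed radius are integrated first, and the supremum over the radii is taken afterwards. The resulting maximal function is of weak type $(1,1)$ on any family of trajectories that move in a bi-Lipschitz way. Conversely, trajectories on which it is small do move in that way. A stopping time lets us prove both statements together.

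Several ingredients come from earlier work. Covering arguments for tubes that follow a flow appear in the paper of Yang \cite{Ya}, where the tubes are controlled by means of the usual maximal function of $Db$. The anisotropic treatment of the singular part of $Db$ goes back to Bouchut \cite{Bo} and Ambrosio \cite{Am}. The use of an approximate monotonicity in one direction is inspired by \cite{BB}.

Theorem \ref{th:main} is proved in Section \ref{se:proof}, as a consequence of an estimate for approximate solutions. The only deep result that we use is Alberti's rank one theorem. Section \ref{se:stab} gives explicit constants for $W^{1,1}$ fields, and a linear stability estimate for $BV$ fields. The latter also yields short proofs of the uniqueness and compactness theorems for flows in \cite{Am} and \cite{BB}. In Section \ref{se:char} we use Theorem \ref{th:main} to decide which of the possibly many solutions of the differential equation the flow selects.

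\section{Definitions, a covering argument and proof of Theorem \ref{th:main}}\label{se:proof}

The letter $C$ denotes constants that depend only on $n$, and $|B_r|$ is the volume of a ball of radius $r$. Matrices carry the operator norm, and vectors are split as $z=(z_1,z^\perp)\in\R\times\R^{n-1}$. Derivatives $D$, convolutions and means act on the space variable only. We write $\A_ru(x)$ for the mean of $u$ over $B(x,r)$. If $u\in C^1$, differentiation in the radius gives
\begin{equation}\label{eq:mean}
|u(x)-\A_ru(x)|\le\int_0^r\A_{r'}|Du|(x)\,dr'.
\end{equation}

\begin{definition}
Let $I$ be a compact interval. A {\it plan} on $I$ is a Borel measure $\eta$ on $C(I;\R^n)$ that is concentrated on absolutely continuous curves and satisfies $\eta\{\gamma:\gamma(t)\in E\}\le|E|$ for all $t\in I$ and all Borel sets $E$. Given $L\ge1$ and $\rho\ge0$, a set $G$ of curves is {\it $(L,\rho)$-coherent} on $I$ if
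$$
|\gamma(t)-\xi(t)|\le L\max(|\gamma(s)-\xi(s)|,\rho)\quad\mbox{for all }\gamma,\xi\in G\mbox{ and } s,t\in I.
$$
\end{definition}

For a plan $\eta$ and a Borel function $F\ge0$ on $I\times\R^n$ we have
\begin{equation}\label{eq:plan}
\int\!\!\int_I F(t,\gamma(t))\,dt\,d\eta(\gamma)\le\|F\|_1 .
\end{equation}
A set that is $(L,\rho)$-coherent on each of $N$ consecutive intervals is $(L^N,\rho)$-coherent on their union. We shall deduce Theorem \ref{th:main} from the following more general statement.

\begin{theorem}\label{th:plan}
Let $b\in L^1(0,T;BV(\R^n))$ and $\eps>0$. There is $L=L(b,\eps)$ with the following property. If $0\le\delta<\infty$ and $\eta$ is a plan on $[0,T]$ with
$$
\int\!\!\int_0^T|\gamma'(t)-b(t,\gamma(t))|\,dt\,d\eta(\gamma)\le\delta,
$$
then there is an $(L,\delta)$-coherent Borel set $G$ with $\eta(G^c)\le\eps$.
\end{theorem}

The core of the proof is the next proposition. It concerns smooth fields whose derivative is, up to an error, a stretching in the direction $e_1$. For $W^{1,1}$ fields only the case $f=0$ is needed.

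\begin{proposition}\label{pr:cover}
For every $\Lambda\ge1$ there is $\beta=\beta(n,\Lambda)\in(0,10^{-3})$ such that the following holds. Let $I=[0,\tau]$, let $U\subset\R^n$ be open, and let $0<\rho<\infty$ and $\rho\le R\le\infty$. Let $v$ be a Borel vector field on $I\times\R^n$, of class $C^1$ in $x$, with
\begin{equation}\label{eq:H1}
|Dv-f\,e_1\otimes e_1|\le w+\ell(t)\quad\mbox{a.e. in }I\times U,
\end{equation}
where $f,w\in L^1(I\times U)$ and $\ell\in L^1(I)$ are non-negative and $\int_I\ell\le\beta$. Let $\eta$ be a plan on $I$ such that $\eta$-almost every curve satisfies
\begin{equation}\label{eq:H2}
\int_I|\gamma'-v(t,\gamma)|\,dt\le\beta\rho,\qquad \int_I|\gamma'|\,dt\le\beta R,\qquad \bigcup_{t\in I}B(\gamma(t),2R)\subset U.
\end{equation}
Then there is a $(40\Lambda,\rho)$-coherent Borel set $G$ with
$$
\eta(G^c)\le C\big(\Lambda^{-1}\|f\|_1+\beta^{-1}\|w\|_1\big).
$$
The same is true if $f$ is replaced by $-f$ in \eqref{eq:H1}.
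\end{proposition}

\begin{proof}
The last statement follows by reversing time. We choose
$$
\alpha=\frac1{100\Lambda},\qquad\theta_0=\Big(\frac{\alpha}{16\Lambda}\Big)^2,\qquad\beta=\frac{\alpha}{10+2(2/\theta_0)^n}.
$$
Set $F=f/\Lambda+w/\beta$ on $I\times U$ and $F=0$ elsewhere. Then $w\le\beta F$ and $|Dv|\le2\Lambda F+\ell$ on $I\times U$. For a curve $\gamma$ write
$$
F_\gamma(t,r)=\int_0^t\A_rF(s,\gamma(s))\,ds,\qquad F_\gamma^*(t)=\sup_{r\ge\rho}F_\gamma(t,r).
$$
The function $F^*_\gamma$ is non-decreasing and vanishes at $0$. It is continuous, since its increment over an interval $J$ is at most $|B_\rho|^{-1}\int_{J\times\R^n}F$.

Let $G_0$ consist of the absolutely continuous curves that satisfy \eqref{eq:H2} and
\begin{equation}\label{eq:G0}
\int_0^\rho F_\gamma(\tau,r)\,r^{-1/2}\,dr\le\rho^{1/2}.
\end{equation}
By \eqref{eq:plan} and Chebyshev's inequality, $\eta(G_0^c)\le2\|F\|_1$. We call $\gamma\in G_0$ {\it alive} at time $t$ if $F_\gamma^*(t)\le1$.

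\smallskip
{\it Step 1: pairs of curves that are alive.} Let $\gamma$ be alive at time $t$, let $r\in[\rho,R]$ be finite, and let $0<\theta\le1$. Using \eqref{eq:G0} for the radii below $\rho$, we get
$$
\int_0^{\theta r}F_\gamma(t,r')\,dr'\le(\theta r\rho)^{1/2}+\theta r\le2\theta^{1/2}r.
$$
Hence \eqref{eq:mean} and \eqref{eq:H2} give
\begin{equation}\label{eq:follow}
\int_0^t|\gamma'-\A_{\theta r}v(s,\gamma)|\,ds\le(4\Lambda\theta^{1/2}+2\beta)r.
\end{equation}

Now let both $\gamma$ and $\xi$ be alive at time $t$. Put $h=\gamma-\xi$ and $r=\max(\rho,\max_{[0,t]}|h|)$. We claim that
\begin{equation}\label{eq:ode}
h'=a\,h_1e_1+q\quad\mbox{on }[0,t],\qquad\mbox{where }a\ge0\mbox{ and }\int_0^t|q|\,ds\le\alpha r.
\end{equation}
If $r>R$, we take $a=0$ and use the bound on the lengths in \eqref{eq:H2}. If $r\le R$, we integrate $D\A_{\theta_0r}v=\A_{\theta_0r}Dv$ over the segment from $\xi(s)$ to $\gamma(s)$. All the balls involved lie in $B(\gamma(s),2r)\subset U$, so that by \eqref{eq:H1}
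$$
\big|\A_{\theta_0r}v(s,\gamma)-\A_{\theta_0r}v(s,\xi)-a\,h_1e_1\big|\le r\big(\beta(2/\theta_0)^n\A_{2r}F(s,\gamma)+\ell(s)\big).
$$
Here $a(s)\ge0$ is the mean of $\A_{\theta_0r}f$ over the segment. Together with \eqref{eq:follow} for both curves this yields
$$
\int_0^t|q|\,ds\le\big(8\Lambda\theta_0^{1/2}+\beta(5+(2/\theta_0)^n)\big)r=\alpha r,
$$
as claimed.

By \eqref{eq:ode}, the derivatives of $|h|$ and of $h_1^+=\max(h_1,0)$ are at least $-|q|$ almost everywhere, and $|(h^\perp)'|\le|q|$. In particular $\max_{[0,t]}|h|\le|h(t)|+\alpha r$, whence $r\le m:=\max(\rho,2|h(t)|)$. We conclude that
\begin{align}
|h(0)|&\le m,\label{eq:a}\\
|h^\perp(t)-h^\perp(0)|&\le\alpha m,\label{eq:b}\\
h_1^+(t)&\ge h_1(0)-\alpha m.\label{eq:c}
\end{align}

\smallskip
{\it Step 2: most curves stay alive.} Suppose that $\gamma\in G_0$ is not alive at time $\tau$. By continuity there is a time $t_\gamma$ with $F_\gamma^*(t_\gamma)=1$. Pick $r_\gamma\ge\rho$ with $F_\gamma(t_\gamma,r_\gamma)\ge1/2$. Then the tube
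$$
T_\gamma=\{(s,y):0\le s\le t_\gamma,\ |y-\gamma(s)|<r_\gamma\}
$$
satisfies $\int_{T_\gamma}F\ge|B_{r_\gamma}|/2$. In particular, the radii $r_\gamma$ are bounded.

If two tubes $T_\gamma$ and $T_\xi$ meet at time $s$, then both curves are alive at that time. Hence \eqref{eq:a} gives $|\gamma(0)-\xi(0)|<2(r_\gamma+r_\xi)$. In other words, disjoint balls $B(\gamma(0),2r_\gamma)$ have disjoint tubes. We apply the $5r$-covering lemma to these balls. It follows that all their centers lie in an open set $E_1$ with $|E_1|\le2\cdot10^n\|F\|_1$. Every curve of
$$
G_1=\{\gamma\in G_0:\gamma(0)\notin E_1\}
$$
is alive throughout $I$.

\smallskip
{\it Step 3: most pairs are not stretched.} Call $\gamma\in G_1$ {\it stretched} if there is a partner $\tilde\gamma\in G_1$ with
$$
\max_I|\gamma-\tilde\gamma|>20\Lambda r_\gamma,\qquad\mbox{where now }r_\gamma=\max(\rho,|\gamma(0)-\tilde\gamma(0)|).
$$
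Fix such a partner and write $r=r_\gamma$. Let $t_\gamma$ be the first time at which $|\gamma-\tilde\gamma|=20\Lambda r$. The bound on the lengths gives $19\Lambda r\le2\beta R$, so that $20\Lambda r\le R$. For $s\le t_\gamma$, the open $r$-neighbourhood $S(s)$ of the segment $[\gamma(s),\tilde\gamma(s)]$ is therefore contained in $U$. In this step we put $T_\gamma=\{(s,y):0\le s\le t_\gamma,\ y\in S(s)\}$.

A ball of radius $r$ meets a segment in a set of length at most $2r$. Thus, by Fubini's theorem,
$$
|\A_rv(s,\gamma)-\A_rv(s,\tilde\gamma)|\le\frac{4\Lambda r}{|B_r|}\int_{S(s)}F(s,y)\,dy+20\Lambda r\,\ell(s).
$$
We integrate over $[0,t_\gamma]$ and use \eqref{eq:follow} with $\theta=1$, to obtain
$$
19\Lambda r\le(8\Lambda+4\beta+20\Lambda\beta)r+\frac{4\Lambda r}{|B_r|}\int_{T_\gamma}F .
$$
Consequently $\int_{T_\gamma}F\ge|B_{r_\gamma}|$.

Assume next that $\gamma$ and $\xi$ are stretched, that $r=r_\gamma\ge r_\xi$, and that their tubes meet at time $s$. We claim that $z=\xi(0)-\gamma(0)$ satisfies $|z|<8r$. Let $h$ be any of the four differences between one of $\xi,\tilde\xi$ and one of $\gamma,\tilde\gamma$. Then $|h(0)-z|\le2r$ and $|h(s)|\le42\Lambda r$. Hence \eqref{eq:b} and \eqref{eq:c} hold at time $s$ with $\alpha m\le r$, and so
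$$
|h^\perp(s)-z^\perp|\le3r,\qquad h_1^+(s)\ge z_1-3r.
$$
Since the two segments are within distance $2r$ of each other, some convex combination of the four vectors $h(s)$ has length at most $2r$. The first inequality thus gives $|z^\perp|\le5r$. If $z_1>5r$, the second one would give $h_1(s)>2r$ for all four differences, which is impossible. Applying the same argument to $-h$ we get $|z_1|\le5r$, and the claim follows.

Thus disjoint balls $B(\gamma(0),8r_\gamma)$ have disjoint tubes. As in Step 2, the initial points of all stretched curves lie in an open set $E_2$ with $|E_2|\le40^n\|F\|_1$. The set $G=\{\gamma\in G_1:\gamma(0)\notin E_2\}$ satisfies
$$
\eta(G^c)\le\eta(G_0^c)+|E_1|+|E_2|\le C\|F\|_1.
$$
If $h$ is the difference of two curves of $G$ and $s\in I$, then by \eqref{eq:a}
$$
\max_I|h|\le20\Lambda\max(\rho,|h(0)|)\le40\Lambda\max(\rho,|h(s)|).
$$
This completes the proof.
\end{proof}

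The next lemma allows us to let $\rho$ tend to zero.

\begin{lemma}\label{le:limit}
Let $\eta$ be a plan and let $G_k$ be $(L,\rho_k)$-coherent Borel sets, where $\rho_k\to0$ and $\limsup_k\eta(G_k^c)\le\eps$. Then there is a closed $(L,0)$-coherent set $G$ with $\eta(G^c)\le\eps$.
\end{lemma}

\begin{proof}
Along a subsequence, the characteristic functions of $G_k^c$ converge weakly in $L^2(\eta)$ to some $\psi$ with $0\le\psi\le1$ and $\int\psi^2d\eta\le\eps$. Let $G$ be the support of $(1-\psi)\eta$. Since $\psi=1$ almost everywhere outside $G$, we have $\eta(G^c)\le\eps$.

A ball $V\subset C(I;\R^n)$ centered at a curve of $G$ has finite measure, and hence $\eta(V\cap G_k)\to\int_V(1-\psi)\,d\eta>0$. Thus every curve of $G$ is a uniform limit of curves $\gamma_k\in G_k$, along our fixed subsequence. The coherence inequality passes to the limit.
\end{proof}

Alberti's rank one theorem \cite{Al} states that for $u\in BV(\R^n;\R^n)$ the density of the singular part $D^su$ with respect to $|D^su|$ has rank one $|D^su|$-almost everywhere. We apply it to almost every $b(t,\cdot)$. As a measure on $[0,T]\times\R^n$, the derivative of $b\in L^1(0,T;BV(\R^n))$ then takes the form
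\begin{equation}\label{eq:dec}
Db=H\,dx\,dt+M\sigma,\qquad\sigma=|D^sb(t,\cdot)|\,dt.
\end{equation}
Here $H\in L^1$, the measure $\sigma$ is finite, and $M$ is a Borel function with values in the compact set $\mathcal R=\{e\otimes e':|e|=|e'|=1\}$.

\begin{proof}[Proof of Theorem \ref{th:plan}]
We may assume that $\eps<1$, and it is enough to obtain $\eta(G^c)\le C\eps$. By Lemma \ref{le:limit} we may also assume that $\delta>0$.

\smallskip
{\it Choice of parameters.} These will depend only on $b$ and $\eps$. Put
$$
K=1+\sigma([0,T]\times\R^n),\qquad\Lambda=K/\eps,\qquad\beta=\beta(n,\Lambda),\qquad\kappa=\eps\beta/K.
$$
Choose a uniformly continuous matrix function $M'$ with $\int|M-M'|\,d\sigma\le\eps\kappa\beta$. Then choose $d>0$ so that $M'$ oscillates by at most $\eps\kappa\beta/K$ on sets of diameter at most $11d$, and put $R=\kappa d/2$. Take $\lambda$ so large that
$$
\|(|H|-\lambda)^+\|_1\le\eps\kappa\beta,\qquad\|(|b|-\lambda)^+\|_1\le\eps\beta R/3.
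$$
Finally, divide $[0,T]$ into $N$ intervals $I_j=[t_j,t_{j+1}]$ of length $\tau\le d$, where $\lambda\tau\le\min(\kappa\beta,\beta R/3)$.

Cover $\R^n$ by balls $B^i$ of radius $d$ so that the balls $5B^i$ have overlap at most $C$. In each cell $Z=I_j\times5B^i$ fix a point $z$, and let $M_Z$ be an element of $\mathcal R$ nearest to $M'(z)$. As $M$ takes values in $\mathcal R$, we have $|M-M_Z|\le2|M-M'(z)|$. Therefore
\begin{equation}\label{eq:polar}
\sum_Z\int_Z|M-M_Z|\,d\sigma\le C\eps\kappa\beta.
\end{equation}

\smallskip
{\it Reduction to short curves.} Let $v=b*\varphi$, where $\varphi\ge0$ is a mollifier supported in $B(0,d)$ with $\|v-b\|_1\le\delta$. Put $\rho=2\delta/(\eps\beta)$. We keep only the curves with
$$
\int_0^T\big(|\gamma'-b(t,\gamma)|+|b-v|(t,\gamma)\big)\,dt\le\beta\rho,\qquad\int_0^T(|b|-\lambda)^+(t,\gamma)\,dt\le\frac{\beta R}3.
$$
By \eqref{eq:plan} we have discarded measure at most $2\eps$. On each $I_j$, the remaining curves have length at most $2\beta R/3+\beta\rho$.

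If $\rho>R/3$, this length is at most $\rho$, and the remaining curves already form a $(3,\rho)$-coherent set on each $I_j$. So assume that $\rho\le R/3$, in which case the lengths are at most $\beta R$.

\smallskip
{\it The estimate in one cell.} Fix $Z=I_j\times5B^i$ and write $M_Z=e\otimes e'$. Choose an orthogonal matrix $O$ with $Oe=e_1$, write $Oe'=(c,\zeta)$, and put $P={\rm diag}(\kappa,1,\ldots,1)\,O$. Then
$$
|P|\le1,\qquad|P^{-1}|=\kappa^{-1},\qquad|\det P|=\kappa,\qquad PM_ZP^{-1}=e_1\otimes(c,\kappa\zeta).
$$
It follows from \eqref{eq:dec} that
$$
|P\,Dv\,P^{-1}-c\,(\sigma*\varphi)\,e_1\otimes e_1|\le w+\lambda/\kappa,
$$
where
$$
w=\kappa\,\sigma*\varphi+\kappa^{-1}(|M-M_Z|\sigma)*\varphi+\kappa^{-1}(|H|-\lambda)^+*\varphi .
$$
Hence the field $Pv(t,P^{-1}y)$ satisfies \eqref{eq:H1}, with one of the two signs, on $I_j\times U$, where $U=P(4B^i)$. Here $\ell=\lambda/\kappa$, and the functions $f=|c|\,\sigma*\varphi$ and $w$ are evaluated at $P^{-1}y$.

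Restrict $\eta$ to the remaining curves with $\gamma(t_j)\in2B^i$, take the image under $\gamma\mapsto P\gamma|_{I_j}$, and multiply it by $\kappa$. The result is a plan on $I_j$. It satisfies \eqref{eq:H2}, because $|P|\le1$, the curves $\gamma|_{I_j}$ stay in $3B^i$, and $2R/\kappa=d$. We apply Proposition \ref{pr:cover}. The change of variables multiplies the $L^1$-norms by $\kappa$ as well, so this factor cancels. Thus, after discarding curves of $\eta$-measure at most
$$
C\Big(\frac{\sigma(Z)}{\Lambda}+\frac{\kappa\,\sigma(Z)}{\beta}+\frac1{\kappa\beta}\int_Z|M-M_Z|\,d\sigma+\frac1{\kappa\beta}\int_Z(|H|-\lambda)^+\Big),
$$
the curves with $\gamma(t_j)\in2B^i$ form a $(40\Lambda/\kappa,\rho)$-coherent set on $I_j$.

\smallskip
{\it Conclusion.} By \eqref{eq:polar} and the choice of the parameters, the measure discarded in all the cells together is at most $C\eps$. Let $G$ be the set of curves that are left, and let $\gamma,\xi\in G$.

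If $|\gamma(t_j)-\xi(t_j)|<d$, then both points lie in some $2B^i$, and the preceding estimate applies on $I_j$. Otherwise $|\gamma-\xi|$ changes on $I_j$ by a factor of at most $3$, since it changes by at most $2\beta R\le d/2$. In all cases $G$ is $((40\Lambda/\kappa)^N,\rho)$-coherent on $[0,T]$. We may take $L=2(40\Lambda/\kappa)^N/(\eps\beta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $W_k$ be the set of those $x$ for which $X(\cdot,x)$ is a solution starting at $x$ that stays in $B(0,k)$. These sets increase to a set of full measure. By \eqref{eq:comp}, the image of $\Theta^{-1}dx|_{W_k}$ under $x\mapsto X(\cdot,x)$ is a plan.

Multiply $b$ by a smooth cut-off function that equals one on $B(0,k)$, and apply Theorem \ref{th:plan} with $\delta=0$. We obtain a set $\Omega_k\subset W_k$ with $|W_k\setminus\Omega_k|\le2^{-k}$, on which all the maps $X(t,\cdot)$ are $L_k$-bi-Lipschitz.

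The sets $\Omega_k'=\bigcap_{j\ge k}\Omega_j$ increase, and by the Borel-Cantelli lemma their union has full measure. On this union put $g(x)=L_k$, where $k$ is the first index with $x\in\Omega_k'$, and put $g=1$ elsewhere. Then \eqref{eq:main} holds.

For the last assertion, extend $X(t,\cdot)$ from $\Omega_k$ to a Lipschitz map of $\R^n$ and use Rademacher's theorem at the density points of $\Omega_k$. The lower bi-Lipschitz bound makes the differential invertible at these points.
\end{proof}

The following example shows that \eqref{eq:log} can be useless even for very simple $W^{1,1}$ fields. It is built on the function used in \cite[Section 4]{KS} to separate $W^{1,1}$ from the Hardy-Sobolev space.

\begin{example}
Let $u$ be the odd function with $u(s)=1/\log(1/s)$ for $0<s\le1/e$ and $u(s)=1$ for $s>1/e$. The planar field $b(x)=(u(x_2),1)$ is divergence free and belongs to $W^{1,1}_{loc}$. Suppose that $b$ satisfies \eqref{eq:haj} with some measurable $g$. For almost every trajectory $\gamma$ that crosses the line $x_2=0$, say at time $t_0\in(0,T)$, we have
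$$
2u(s)\le2\sqrt2\,s\,\big(g(\gamma(t_0+s))+g(\gamma(t_0-s))\big)\quad\mbox{for a.e. small }s>0.
$$
Since $u(s)/s$ is not integrable at the origin, $g$ has infinite integral along all these trajectories.
\end{example}

\section{Explicit bounds and stability}\label{se:stab}

If the structure of the singular part is not used, Proposition \ref{pr:cover} gives constants that depend only on the dimension.

\begin{theorem}\label{th:explicit}
Let $X$ be a regular Lagrangian flow of $b\in L^1(0,T;BV(\R^n))$. Assume that $|Db|\le\nu+\ell(t)\,dx\,dt$, where $\nu=\nu_t\,dt$ is a finite measure and $0\le\ell\in L^1(0,T)$. Then there is a set $E$ with
$$
|E|\le C\,\Theta\,\nu([0,T]\times\R^n)
$$
such that all the maps $X(t,\cdot)$ are $40\exp(C\|\ell\|_1)$-bi-Lipschitz on $\R^n\setminus E$.
\end{theorem}

\begin{proof}
Let $\eta$ be the image of $\Theta^{-1}dx$ under $x\mapsto X(\cdot,x)$, and let $\beta=\beta(n,1)$. Divide $[0,T]$ into $N\le1+\|\ell\|_1/\beta$ intervals, on each of which $\ell$ has integral at most $\beta$.

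Given $k\ge1$, choose a mollification $v=b*\varphi$ with $\|v-b\|_1\le\beta/k^2$. Outside a set of $\eta$-measure at most $1/k$, the curves satisfy \eqref{eq:H2} with $\rho=1/k$, $R=\infty$ and $U=\R^n$. On each interval we apply Proposition \ref{pr:cover} with $f=0$ and $w=\nu*\varphi$. This gives a $(40^N,1/k)$-coherent set whose complement has measure at most $1/k+C\nu([0,T]\times\R^n)$. Lemma \ref{le:limit} completes the proof.
\end{proof}

For $\ell=0$ we see that the flow is $40$-bi-Lipschitz outside a set whose measure is controlled by the total mass of $Db$. If $b\in L^1(0,T;W^{1,1})$ and $\lambda>0$, the flow is $40e^{C\lambda T}$-bi-Lipschitz outside a set of measure at most
$$
C\,\Theta\int_0^T\!\!\int_{\R^n}(|Db|-\lambda)^+\,dx\,dt.
$$
For fixed $\Theta$, this estimate is uniform over families of fields with uniformly integrable derivatives.

\begin{remark}
The constant in Theorem \ref{th:plan} depends on $b$ itself. We do not know whether it can be bounded in terms of $\eps$ and $\|b\|_{L^1(BV)}$ alone. On the torus, a bound $\log L\le C(\eps)(1+\|b\|_{L^1(BV)})$ would imply Bressan's mixing conjecture by the argument of \cite[Section 6]{CD}, and is therefore ruled out by \cite{BC}.
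\end{remark}

We turn to the dependence of the flow on the field. No regularity is required of the fields $b^1$ and $b^2$ below.

\begin{corollary}\label{co:stab}
Let $b\in L^1(0,T;BV_{loc}(\R^n))$, let $B$ be a ball and let $\eps,\Theta>0$. There is a constant $L$ with the following property. Let $X^1$ and $X^2$ be regular Lagrangian flows of Borel fields $b^1$ and $b^2$, both satisfying \eqref{eq:comp}. Then
$$
\max_{0\le t\le T}|X^1(t,x)-X^2(t,x)|\le L\sum_{i=1}^2\|b^i-b\|_{L^1((0,T)\times B)}
$$
for all $x$ whose two trajectories stay in $B$, apart from a set of measure at most $\eps$.
\end{corollary}

\begin{proof}
After a cut-off outside $B$ we have $b\in L^1(0,T;BV(\R^n))$. Let $W$ be the set of points in question, and let $\eta_i$ be the image of $dx|_W$ under $x\mapsto X^i(\cdot,x)$. Then $\eta=(\eta_1+\eta_2)/(2\Theta)$ is a plan. It satisfies the hypothesis of Theorem \ref{th:plan} with $\delta$ equal to the sum above, which we may assume to be finite.

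Apply that theorem with $\eps/(2\Theta)$ in place of $\eps$. For $x\in W$ outside a set of measure at most $\eps$, both trajectories belong to $G$ and agree at time zero. The estimate follows from the coherence of $G$.
\end{proof}

\begin{remark}
The choice $b^1=b^2=b$ shows that a field in $L^1(0,T;BV_{loc})$ has at most one regular Lagrangian flow.

Next, let uniformly bounded fields $b^k$ converge to $b$ in $L^1_{loc}$, and let their flows satisfy \eqref{eq:comp} with a common $\Theta$. By Corollary \ref{co:stab} the flows converge locally in measure, uniformly in time. Since bounded sets of $BV((0,T)\times\R^n)$ are precompact in $L^1_{loc}$, this contains Bressan's compactness conjecture. These conclusions are known from \cite{Am} and \cite{BB}. The new feature is the linear rate, which cannot be improved even for constant fields.

For instance, if $b$ is bounded and has bounded divergence, the flows of its mollifications at scale $r$ converge to the flow of $b$ at the rate $O(r)$, locally in measure.
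\end{remark}

\section{A pointwise characterization of the trajectories}\label{se:char}

Condition \eqref{eq:comp} concerns the family of all trajectories, and says nothing about a single one. Some selection is needed, because for divergence free Sobolev fields the initial value problem may have several solutions for a set of initial points of positive \cite{BCD}, or even full \cite{Ku}, measure.

Our last result makes the selection curve by curve. The condition is an analogue along the curve of Calder\'on's maximal function of mean oscillation, and it does not depend on the representative of $b$.

\begin{theorem}\label{th:char}
Let $b$ and $X$ be as in Theorem \ref{th:main}. For almost every $x$, the trajectory $X(\cdot,x)$ is the one and only absolutely continuous curve $\xi:[0,T]\to\R^n$ with $\xi(0)=x$ and
\begin{equation}\label{eq:char}
\liminf_{r\to0}\ \frac1{r^{n+1}}\int_0^T\!\!\int_{B(\xi(t),r)}|b(t,y)-\xi'(t)|\,dy\,dt<\infty.
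\end{equation}
\end{theorem}

We need a simple consequence of the invariance of domain.

\begin{lemma}\label{le:dense}
Let $x\in\Omega$ be a density point of a measurable set $\Omega\subset\R^n$, let $L\ge1$ and $0<\theta<1$, and put $c_0=\frac12|B_1|(2L)^{-n}$. There is $r_0>0$ such that
$$
|\{z\in\Omega:|\Phi(z)-y|<\theta r\}|\ge c_0(\theta r)^n
$$
whenever $\Phi:\Omega\to\R^n$ is $L$-bi-Lipschitz, $0<r<r_0$ and $|y-\Phi(x)|\le r$.
\end{lemma}

\begin{proof}
Suppose that the inequality fails for $\Phi_k$, $y_k$ and $r_k\to0$. Extend $\Phi_k$ to an $L$-Lipschitz map of $\R^n$. Along a subsequence, the maps $u\mapsto(\Phi_k(x+r_ku)-\Phi_k(x))/r_k$ converge locally uniformly to a map $\phi$.

Since $x$ is a density point, $\phi$ is $L$-bi-Lipschitz on all of $\R^n$. Its image is closed, and it is open by the invariance of domain, so $\phi$ is onto. We may thus assume that $(y_k-\Phi_k(x))/r_k\to\phi(u_0)$ for some $u_0$.

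For large $k$, the set under consideration contains $\Omega\cap B(x+r_ku_0,\theta r_k/(2L))$. As $x$ is a density point, $\Omega$ eventually fills more than half of this ball. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:char}]
Let $W_k$ and $\Omega_k$ be as in the proof of Theorem \ref{th:main}. By \eqref{eq:comp} and the usual estimate for translates of $BV$ functions, we have for $r<1$
\begin{multline*}
\int_{W_k}\int_0^T\!\!\int_{B(X(t,x),r)}|b(t,y)-b(t,X(t,x))|\,dy\,dt\,dx\\
\le C\,\Theta\, r^{n+1}|Db|\big([0,T]\times B(0,k+1)\big).
\end{multline*}
By Fatou's lemma, almost every trajectory satisfies \eqref{eq:char}.

For the uniqueness, let $\Omega=\Omega_k$ and $L=L_k$ for some $k$, and let $x\in\Omega$ be a density point of $\Omega$. Almost every point is of this kind. Let $\xi$ start at $x$ and satisfy \eqref{eq:char}. Then there are a constant $Q$ and arbitrarily small $s>0$ with
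$$
\int_0^T\!\!\int_{B(\xi(t),2s)}|b(t,y)-\xi'(t)|\,dy\,dt\le Qs^{n+1}.
$$
Fix an integer $N>Q\Theta/c_0$ and put $\theta=(2+3L^2N)^{-1}$. Take $s$ as above, so small that Lemma \ref{le:dense} applies with $r=s/\theta$. Choose $0=t_0\le\cdots\le t_N=T$ so that each interval $[t_j,t_{j+1}]$ contributes less than $c_0s^{n+1}/\Theta$ to the integral.

We construct points $z_j\in\Omega$ with
\begin{equation}\label{eq:chain}
|z_j-x|\le3Ljs,\qquad|X(t_j,z_j)-\xi(t_j)|\le2s,
\end{equation}
beginning with $z_0=x$. Suppose that $z_j$ has been found and $j<N$. Then $|\xi(t_j)-X(t_j,x)|\le(2+3L^2j)s\le r$. By Lemma \ref{le:dense}, the set
$$
V=\{z\in\Omega:|X(t_j,z)-\xi(t_j)|<s\}
$$
has measure at least $c_0s^n$.

If the trajectory of $z\in V$ reaches distance $2s$ from $\xi$ during $[t_j,t_{j+1}]$, then
$$
s\le\int_{t_j}^{t_{j+1}}\chi_{B(\xi(t),2s)}(X(t,z))\,|b(t,X(t,z))-\xi'(t)|\,dt.
$$
By \eqref{eq:comp}, the integral of the right hand side over $z\in V$ is less than $c_0s^{n+1}\le s|V|$. Hence there is $z_{j+1}\in V$ whose trajectory stays within $2s$ of $\xi$ on all of $[t_j,t_{j+1}]$. Comparing the positions at time $t_j$ gives $|z_{j+1}-z_j|\le3Ls$, and \eqref{eq:chain} follows for $j+1$.

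The construction shows that $|\xi(t)-X(t,x)|\le(2+3L^2N)s$ for all $t\in[0,T]$. Since $N$ does not depend on $s$, we conclude that $\xi=X(\cdot,x)$.
\end{proof}

\end{document}
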